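# On the Size of Approximate Distance Labels in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $(1+\varepsilon)$-approximate distance labeling of a weighted graph gives each vertex a label, so that any distance can be estimated within a factor of $1+\varepsilon$ from the labels of its two endpoints. For graphs excluding a fixed minor, the best published labels have $O(\varepsilon^{-1}\log n)$ words. We prove that $\varepsilon^{-1/2}\log^{O(1)}(n/\varepsilon)$ words suffice, even for hub labels, and that the exponent $1/2$ is optimal. To handle excluded minors we prove an exact embedding theorem: every such graph can be represented in a planar graph, with polylogarithmically many copies of each vertex, so that the distance between two vertices equals the least distance between their copies.

## 1 Introduction

*Distance labelings* are representations of a graph metric that are distributed among the vertices. Each vertex receives a label, and a distance query must be answered from two labels alone. In a *hub labeling*, introduced by Cohen, Halperin, Kaplan and Zwick [5], the label of $v$ lists a set $L(v)$ of vertices together with their distances from $v$. The labeling has *stretch* $1+\varepsilon$ if every two vertices $s,t$ have a hub $x\in L(s)\cap L(t)$ with
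$$d(s,x)+d(x,t)\le(1+\varepsilon)\,d(s,t).$$
Its *size* is $\max_v|L(v)|$. Labelings are used in routing, in object location, and as distance oracles for road networks.

Exact labels are necessarily long. Gavoille, Peleg, Pérennes and Raz [10] proved that weighted planar graphs need $\Omega(\sqrt n)$ bits. With stretch $1+\varepsilon$, Thorup [18] and Klein [12] obtained labels of $O(\varepsilon^{-1}\log n)$ words for undirected planar graphs. They separate the graph recursively by shortest paths, and each vertex remembers $O(1/\varepsilon)$ *portals* on each relevant path. Abraham and Gavoille [1] found such path separators in every graph class that excludes a fixed minor, and obtained the same bound there.

Later work improved the corresponding centralized data structures. Kawarabayashi, Klein and Sommer [11] reduced their space to linear in minor-free graphs, and Le [14] gave planar oracles whose dependence on $1/\varepsilon$ is subpolynomial. These oracles consult shared tables and do not yield shorter labels. We know of no published labeling for these classes with sublinear dependence on $1/\varepsilon$ and polylogarithmic dependence on $n$.

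Related problems point in different directions. In the Euclidean plane, Le and Solomon [15] used Steiner points to reduce the sparsity of spanners from $1/\varepsilon$ to about $1/\sqrt\varepsilon$. Their gain comes from the fact that a sideways displacement lengthens a straight segment only to second order, and a weighted graph has no such smoothness. For planar metrics, Bhore et al. [3] obtained Steiner spanners with nearly linear dependence on $1/\varepsilon$, and stated their belief that linear dependence is optimal.

### 1.1 Our Contribution

We determine the exponent of $1/\varepsilon$ for graphs that exclude a fixed minor. For every fixed $h$ we prove the following.

- **Claim 1.** Every weighted $K_h$-minor-free graph has a hub labeling of stretch $1+\varepsilon$ and size $O(\varepsilon^{-1/2}\log^{20}(n/\varepsilon))$ (Theorem 22).
- **Claim 2.** Every such graph can be represented without distortion in a planar graph, with $O(\log^5 n)$ designated copies of each vertex (Theorem 11).
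- **Claim 3.** Labels of any kind need $\Omega(\varepsilon^{-1/2})$ bits, already in planar graphs with $O(\varepsilon^{-2})$ vertices (Theorem 24).

Claim 1 improves the bound of [1] as soon as $1/\varepsilon$ exceeds a fixed power of $\log n$. We have not optimized that power. Claim 3 is a short application of the counting method of [10].

Embeddings with several copies of each vertex were studied by Bartal and Mendel [2] and, under the name *clan embeddings*, by Filtser and Le [9]. Their host graphs are trees or have low treewidth, and distances are distorted. Claim 2 may also be compared with random embeddings into planar graphs, which need logarithmic distortion even for graphs of bounded treewidth [4].

### 1.2 Intuition

By the graph minor structure theorem, the main obstacle to Claim 2 is a *vortex*: a graph of bounded pathwidth attached along a face. A shortest path may enter and leave a vortex many times, and may cross other paths there without meeting them. However, each excursion into the planar part fences off a stretch of the vortex. Another shortest path cannot cross this fence twice, so it must use one of a few vertices at the ends of the fence. This lets us replace all visits of a path to the vortex by a visit to a single vertex, whose connections can be drawn without crossings.

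It then remains to serve the paths that cross a line of $N\approx1/\varepsilon$ portals in a planar graph. We divide the portals into windows, and the sources using a window into blocks that arrive from nearly the same direction. A telescoping sum shows that all but about $N$ blocks can be served by one hub each. A source needs one hub for each of its roughly $\sqrt N$ windows. The harder part is to show that a target also needs only about $\sqrt N$ hubs. Its paths can move back across the order of the sources only by using sources that have recently been overtaken by many others. After we delete the most extreme members of each block, this can happen only rarely.

## 2 Preliminaries

Graphs are undirected and have nonnegative edge lengths. Only pairs at finite distance need to be served. We assume $0<\varepsilon\le1$, and hidden constants may depend on $h$.

Breaking ties by a sufficiently small generic increase of the lengths selects one *canonical* shortest path between each two vertices. Subpaths of canonical paths are canonical. Hence two canonical paths that meet do so in a common subpath.

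**Definition 1 (cover).** A *cover* of $G$ is a graph $H$ with a map $\pi:V(H)\to V(G)$ such that every edge $xy$ has length at least $d_G(\pi x,\pi y)$. Some of the vertices in $\pi^{-1}(v)$ are designated as the *ports* of $v$. The *load* is the largest number of ports of a vertex. The cover *realizes* a pair $s,t$ if some port of $s$ and some port of $t$ are at distance $d_G(s,t)$. It is *exact* if it realizes all pairs.

Loads add under disjoint union and multiply under composition. The pairs that have a shortest path through a given vertex $b$ are realized by a *star*, in which a copy of $b$ is joined to one port of each vertex concerned. Whenever we create an edge in a cover, its length is the distance between the images of its ends, and we omit it if this is infinite.

We sometimes triangulate an embedded graph with auxiliary vertices and edges, each new edge being longer than all original edges together. Auxiliary vertices and edges this long are erased from the resulting cover.

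The next lemma is the usual centroid decomposition, obtained by splitting recursively at a balanced node or edge.

**Lemma 2.** In a tree with $m$ nodes, each node can be given a list of $O(\log m)$ nodes so that any two lists share a node on the path between their owners. If the maximum degree is three, the same holds for lists of edges and distinct owners.

We apply it to dual trees, as in the planar separator theorem [16]. Given a spanning tree of a plane triangulation, the duals of the remaining edges form a tree on the triangles. Removing a dual edge splits the triangles as the corresponding fundamental cycle does.

## 3 Few planar copies of each vertex

In this section we prove Claim 2. We first treat a disk with one vortex, and then reduce the general case to it.

### 3.1 Definitions

**Definition 3 (rimmed graph).** A *rimmed graph* is a union $G=G_0\cup G_1$ with the following properties.

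- The graph $G_0$ is drawn without crossings in a closed disk. It meets the boundary exactly in the *rim* vertices $w_1,\dots,w_m$, in this order.
- The *vortex* $G_1$ shares exactly the rim vertices with $G_0$. It has a path decomposition with bags $W_1,\dots,W_m$ of size $O(1)$, where $w_i\in W_i$.

When we delete a rim vertex, we leave an isolated dummy in its place. Fix a balanced binary tree on the indices $1,\dots,m$, and identify its nodes with intervals. For an internal node $A$, let $\operatorname{mid}(A)$ be the last index of its left child.

**Definition 4 (arc).** An *arc* $e$ is a canonical path of $G$ that lies in $G_0$, joins rim vertices $w_i,w_j$ with $i<j$, and has no other rim vertex. Its *node* is the smallest node containing $i$ and $j$. Its *pocket* is the open region bounded by $e$ and the boundary of the disk from $w_i$ to $w_j$. A vertex is *inside* $e$ if it is not in $V(e)\cup W_i\cup W_j$ and it lies in the pocket or in a bag $W_l$ with $i<l<j$.

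By planarity and the definition of a path decomposition,
$$V(e)\cup W_i\cup W_j\ \text{ separates the vertices inside $e$ from all others.}\tag{1}$$

**Lemma 5.** Each vertex $v$ can be given an index $\operatorname{pos}(v)$ so that $\operatorname{pos}(w_i)=i$, every vortex vertex $v$ belongs to $W_{\operatorname{pos}(v)}$, and the node of every arc with $v$ inside contains $\operatorname{pos}(v)$.

*Proof.* For a vortex vertex, any choice with the first two properties has the third. For the other vertices it suffices to show that arcs $e,e'$ with disjoint nodes have disjoint pockets. The nodes in question then form a chain, and we choose an index in the smallest.

The ends of $e'$ lie outside the closed pocket of $e$, and $e\cap e'$ is empty or a subpath. Thus $e'$ does not enter the pocket of $e$. That pocket is connected, and it touches a part of the boundary outside the closed pocket of $e'$. So the two pockets are disjoint. ∎

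### 3.2 Trapping a path under an arc

We find a few vertices that meet all paths using an arc with a given node. If both ends of the path are far away, these vertices do not depend on the path. If only one end is far away, they depend only on the other end.

**Lemma 6.** Each internal node $A$ has a set $X(A)\supseteq W_{\operatorname{mid}(A)}$ of $O(1)$ vortex vertices with the following property. If a canonical path $\gamma$ contains an arc with node $A$, and neither end of $\gamma$ is inside any arc with node $A$, then $\gamma$ meets $X(A)$.

*Proof.* Among the arcs with node $A$, if there are any, choose an arc $e$ with ends $w_i,w_j$ and with $i$ smallest. Add $W_i\cup W_j$ to $W_{\operatorname{mid}(A)}$.

The arc in $\gamma$ has an end $w_l$ with $i\le l\le\operatorname{mid}(A)<j$. If $\gamma$ avoids $W_i\cup W_j$, then $w_l$ is inside $e$. By (1), $\gamma$ meets $e$ both before and after $w_l$. Since $w_l$ is not on $e$, the intersection of these two canonical paths is not a subpath, a contradiction. ∎

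For a leaf $A=\{i\}$ we put $X(A)=W_i$.

**Lemma 7.** For each vertex $s$ and internal node $A$ there is a set $X_s(A)$ of $O(1)$ vortex vertices with the following property. Suppose that a canonical path $\gamma$ starts at $s$, contains an arc $e'$ with node $A$, and ends at a vertex that is not inside any arc with node $A$. Then $\gamma$ meets $X_s(A)$ at or after the last vertex of $e'$.

*Proof.* Consider the arcs with node $A$ that lie on canonical paths from $s$. If two of them share an interior vertex $z$, then both start at the last rim vertex of the canonical path from $s$ to $z$. Hence no two of them have four distinct interleaved ends. They all span the gap after $\operatorname{mid}(A)$, so their index intervals are nested. Let $e$, with ends $w_i,w_j$, have the largest interval, and put $X_s(A)=W_i\cup W_j$.

Let $w_l$ be the last vertex of $e'$, and suppose that $\gamma$ avoids $X_s(A)$ from $w_l$ onward. Then $w_l$ is inside $e$, so by (1) the path later reaches an interior vertex $z$ of $e$. The last rim vertex before $z$ is an end of $e$, and it occurs at or after $w_l$. This is a contradiction. ∎

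### 3.3 Paths that leave the rim

An *exit path* is a path in $G_0-V(G_1)$ that has one whole side on the face containing the boundary of the disk from $w_m$ to $w_1$. No vertex of an exit path is inside an arc.

**Proposition 8.** Let $P$ be an exit path of a rimmed graph $G$ with $n$ vertices. There are $O(\log n)$ plane covers of $G$, each with load $O(\log n)$ and each containing a copy of $P$ with one whole side on a face, such that the following holds. For every vertex $s$ and every $p\in P$, in one of the covers a port of $s$ is at distance $d_G(s,p)$ from that copy of $p$.

*Proof.* Choose a depth in the binary tree and an integer $c\le\max_A|X(A)|$. There are $O(\log n)$ choices, and each gives one cover.

Draw two copies of $G_0$ as mirror images, with their rims facing each other. For every node $A$ of the chosen depth, place between them a *center*: a copy of the $c$-th vertex of $X(A)$, if it exists. Join the center to both copies of $w_i$ for all $i\in A$. The intervals $A$ are disjoint, so the drawing is plane. We use the copy of $P$ in the second copy of $G_0$.

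Put
$$C(s)=\{s\}\cup\bigcup_{A\ni\operatorname{pos}(s)}X_s(A),$$
a set of size $O(\log n)$. The copies of $s$ in the two copies of $G_0$, if any, are ports of $s$. We also attach a pendant port of $s$ to the center of each node that contains $\operatorname{pos}(x)$ for some $x\in C(s)$. The load is $O(\log n)$.

Let $\gamma$ be the canonical path from $s$ to $p$, and let $x$ be its last vertex in $C(s)$. Let $Q$ be the sequence of vortex vertices on $\gamma$ from $x$ onward, including $x$ if it is one. If $Q$ is empty, then $x=s$ and $\gamma$ lies in $G_0$, so the second copy contains it.

Otherwise let $A$ be the smallest node containing the positions of all vertices of $Q$. We claim that $\gamma$ contains a vertex $b\in X(A)$. This is clear if $A$ is a leaf. If it is not, two consecutive vertices of $Q$ have positions in different children of $A$, and there are two cases.

- They are joined by a vortex edge. Then they share a bag, so one of them belongs to $W_{\operatorname{mid}(A)}$.
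- They are joined by an arc with node $A$. If $\operatorname{pos}(s)\in A$, then Lemma 7 gives a vertex of $C(s)$ after $x$, which is impossible. So $\operatorname{pos}(s)\notin A$, and Lemmas 5 and 6 apply to $\gamma$.

Use the cover in which $b$ is the center of $A$. The last vertex $u'$ of $Q$ is a rim vertex with index in $A$. It does not precede $b$, and the rest of $\gamma$ lies in $G_0$. So the center is at distance $d_G(b,p)$ from the copy of $p$.

If $x$ is a vortex vertex, then $\operatorname{pos}(x)\in A$, and $s$ has a pendant port at this center. Otherwise $x=s$, and $Q$ contains all vortex vertices of $\gamma$. In that case we follow $\gamma$ in the first copy of $G_0$ up to the first vertex of $Q$. This is a rim vertex with index in $A$, so it has an edge to the center. In both cases the total length is $d_G(s,b)+d_G(b,p)=d_G(s,p)$. ∎

### 3.4 Putting together

Two of these covers can be glued along their exit paths. This realizes the pairs whose paths cross a separator.

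**Proposition 9.** Every rimmed graph with $n$ vertices has an exact planar cover of polynomial size and load $O(\log^4n)$.

*Proof.* Triangulate the disk. Join each vertex of $G_0$ to its nearest vortex vertex by a canonical path. These *root paths* lie in $G_0$, and form a forest with one rim vertex in each tree. The duals of the other interior edges form a tree on the triangles.

Assign each vertex of $G_0$ to an incident triangle, and each other vertex $v$ to a triangle incident with $w_{\operatorname{pos}(v)}$. A triangle receives $O(1)$ vertices, and we realize their pairs by stars. Lemma 2 gives every vertex a list of $O(\log n)$ edges.

Let $s,t$ be separated in the dual tree by an edge on both lists. Let the root paths of its ends reach the rim at $w_i$ and $w_j$. As in (1), every path from $s$ to $t$ meets $W_i\cup W_j$ or one of these two root paths. For each dual edge we now build covers in which only the vertices that list this edge have ports.

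Stars handle the shortest paths that meet $W_i\cup W_j$. Next let $P$ be the root path ending at $w_i$, with $w_i$ removed; the other root path is treated in the same way. Delete $W_i$, and slit the disk from $w_i$ along $P$. The result is a rimmed graph with rim order $w_{i+1},\dots,w_m,w_1,\dots,w_{i-1}$, because the bags before and after $W_i$ no longer share a vertex. The two copies of $P$, joined at their far end, form an exit path.

Apply Proposition 8. For each ordered pair of the resulting covers, and each choice of one of the two copies of $P$ in each, glue the covers along those copies. Each glued graph is planar, since the path borders a face in both parts. There are $O(\log^2n)$ of them, each with load $O(\log n)$.

Suppose that a shortest path from $s$ to $t$ avoids $W_i$, and meets $P$ first at $p$ and last at $p'$. Its parts from $s$ to $p$ and from $p'$ to $t$ survive the slit. Its middle part is as long as the part of $P$ between $p$ and $p'$, because $P$ is a shortest path. Hence one of the glued graphs realizes the pair. Summing over the lists gives load $O(\log^4n)$. ∎

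We use the structure theorem of Robertson and Seymour [17] in the following form (see also [6, Chapter 12]). Every $K_h$-minor-free graph has a tree decomposition in which adjacent bags share $O(1)$ vertices, and in which every torso becomes *nearly embedded* after the deletion of $O(1)$ apex vertices. The *torso* of a bag is the graph it induces, with its intersection with each adjacent bag made into a clique. A nearly embedded graph is defined as in Definition 3, except that the disk is replaced by a connected surface of Euler genus $O(1)$ with $O(1)$ boundary circles, which carry pairwise disjoint vortices. We may assume that the tree has at most $n$ nodes and that each surface has a boundary circle.

**Lemma 10.** Every nearly embedded graph has an exact cover of linear size and load $O(1)$ that is a disjoint union of stars and one rimmed graph.

The proof unfolds the surface, and is given in Appendix A.

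**Theorem 11.** Every weighted $K_h$-minor-free graph with $n$ vertices has an exact planar cover of polynomial size and load $O(\log^5n)$.

*Proof.* Give each torso edge the distance in $G$ between its ends. Distances in a torso then equal distances in $G$. Stars at the apex vertices, followed by Lemma 10 and Proposition 9, give each torso an exact planar cover of load $O(\log^4n)$.

Choose for each vertex $v$ a home bag containing it, and apply Lemma 2 to the decomposition tree. Let $Z$ be a bag on the list of $v$. If $v\in Z$, its only *gate* in $Z$ is $v$ itself. Otherwise its gates are the vertices that $Z$ shares with the next bag toward the home of $v$. In the cover of the torso of $Z$, attach a pendant copy of $v$ to each port of each gate. These pendant copies are the final ports.

Any two vertices $s,t$ list a common bag $Z$ on the path between their homes. A shortest path from $s$ to $t$ meets $Z$, first at a gate of $s$ and last at a gate of $t$. So the pair is realized. ∎

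## 4 Few hubs for a line of portals

We now construct hubs for paths in a plane graph that end on one face. After ordering the sources, we show that a thin block of sources can share a hub, and that a target uses few blocks.

### 4.1 Definitions

Throughout this section, $H$ is a connected simple plane graph with $n$ vertices and unique shortest paths. The *portals* $v_1,\dots,v_N$ occur in order along its outer face, with consecutive repetitions allowed. Here $N\ge2$ is a power of two, and
$$\sum_{p<N}d(v_p,v_{p+1})\le N\delta.\tag{2}$$
We name portals by their indices, and call an interval $[p,p+1]$ a *gap*. The *dyadic intervals* are those obtained by repeatedly halving $[1,N]$. Put $\lambda=\lceil\log_2(nN)\rceil+1$.

Every vertex $s$ is a *source*, with distance function $f_s(p)=d(s,v_p)$. A target is represented by an arbitrary real function $g$ on the portals. The *foot* of $s$ for $g$ is the smallest $p$ that minimizes $f_s(p)+g(p)$.

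Place $H$ above a horizontal line. Connect the portals by pendant edges of length zero to points $1,\dots,N$ of the line, from left to right. Represent each source by the tip of another pendant edge of length zero. The following three topological lemmas are proved in Appendix A.

**Lemma 12.** Shortest paths between tips of pendant edges can be drawn as simple curves that follow those paths, so that two curves share at most one point. This point is a common end or a proper crossing. Each crossing corresponds to a vertex of both paths, and crossings occur along a curve in the order of their vertices.

Write $s\to p$ for the curve from source $s$ to portal $p$. The curves arriving at $p$ order the sources from left to right *at $p$*. For $p<q$, the curves $s\to p$ and $s\to q$ form the *arch* of $s$ on $[p,q]$. We say that $s$ *encloses* the points under this arch on $[p,q]$. The curves of $s$ do not cross each other. Thus another source is enclosed by $s$ on at most one gap, and is enclosed on an interval exactly when the interval contains that gap.

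**Lemma 13.** Let $p<q$, and let $a$ be left of $c$ at $p$. Exactly one of the following holds.

1. $a$ is right of $c$ at $q$, and $a$ encloses $c$ on $[p,q]$.
2. $a$ is left of $c$ at $q$, neither encloses the other on $[p,q]$, and $a\to q$ crosses $c\to p$.
3. $a$ is left of $c$ at $q$, each encloses the other on $[p,q]$, and $a\to p$ crosses $c\to q$.

**Lemma 14.** The drawing can be chosen, and each source given $O(\lambda)$ *cut gaps*, so that whenever two sources enclose each other on an interval, the interval contains a cut gap of one of them.

### 4.2 An ordering of the sources

A set of sources is *tame* on an interval $I$ if no two of them enclose each other on $I$. Case 3 of Lemma 13 then occurs on no subinterval of $I$. In a tame set, $a$ is *deeper* than $c$, and $c$ is *shallower* than $a$, if $a$ is left of $c$ at the first portal of $I$.

**Lemma 15.** The following hold in a set that is tame on $I$, for portals in $I$.

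1. Once a source is right of a shallower source, it remains so at all later portals.
2. If $a$ is left of $c$ at both $p$ and $q$, where $p<q$, then $f_a(q)-f_a(p)\ge f_c(q)-f_c(p)$.
3. Fix $g$ and compute feet by minimizing over $I$. Let $c$ be shallower than $s$, and let $p$ be the foot of $s$. If the foot of $c$ is less than $p$, then $c$ is left of $s$ at $p$. If it is greater than $p$, then $c$ is right of $s$ at $p$.

*Proof.* If two sources changed order twice, each would enclose the other by Lemma 13. This proves (1).

In (2), the paths $a\to q$ and $c\to p$ share a vertex. Exchanging their tails gives $f_a(p)+f_c(q)\le f_a(q)+f_c(p)$. This is the familiar Monge inequality for planar distances [8].

For (3), let sources $x,y$ have feet $p<q$. Then $f_x(p)+g(p)\le f_x(q)+g(q)$ and $f_y(q)+g(q)<f_y(p)+g(p)$. Hence $f_y(q)-f_y(p)<f_x(q)-f_x(p)$, and by (2), $y$ is not left of $x$ at both $p$ and $q$. By (1), if $y$ is the deeper source it is right of $x$ at $q$, and if it is the shallower source it is right of $x$ at $p$. ∎

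### 4.3 One hub for a thin block

**Lemma 16.** Let $p<q$, and let $a$ be left of $b$ throughout $[p,q]$, in a set that is tame on $[p,q]$. Put
$$\mu=\bigl(f_a(q)-f_a(p)\bigr)-\bigl(f_b(q)-f_b(p)\bigr).$$
There is a vertex $x$ such that, for every source $s$ of the set lying between $a$ and $b$ throughout $[p,q]$ and every $r\in[p,q]$,
$$d(s,x)+d(x,r)\le f_s(r)+2\mu.$$

*Proof.* Let $x$ be the crossing of $a\to q$ and $b\to p$. The curve $b\to p$ is under the arch of $a$ on $[p,q]$ exactly after $x$. Therefore $a\to r$ meets $b\to p$ at a point $y$ at or after $x$; for $r=p$ we take $y=p$.

Similarly, $s\to p$ crosses $a\to q$ at a point $z$. It then runs under the arch without crossing $b\to p$, and arrives to its left. So $z$ is before $x$ on $a\to q$.

If a vertex $u$ is on the path from a source $c$ to a portal $i$, then $d(u,i)-d(u,j)\le f_c(i)-f_c(j)$ for every portal $j$. Applying this at $y$, $z$ and $x$ gives
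$$\begin{aligned}
d(x,r)&\le d(x,p)-d(y,p)+d(y,r)\le d(x,p)+f_a(r)-f_a(p),\\
d(s,x)&\le f_s(p)-d(z,p)+d(z,q)-d(x,q)\le f_s(p)+f_a(q)-f_a(p)-d(x,q),\\
d(x,p)-d(x,q)&\le f_b(p)-f_b(q).
\end{aligned}$$
Together these imply $d(s,x)+d(x,r)\le f_s(p)+f_a(r)-f_a(p)+\mu$.

By Lemma 15, both $f_a-f_s$ and $f_s-f_b$ are nondecreasing on $[p,q]$, and their increases sum to $\mu$. Thus $f_a(r)-f_a(p)\le f_s(r)-f_s(p)+\mu$, which finishes the proof. ∎

### 4.4 Bounding the number of blocks used by a target

Let $S$ be tame on $I$, and let $\mathcal J$ be a family of disjoint subintervals of $I$. Suppose that each $J\in\mathcal J$ has a collection of disjoint *blocks* $B\subseteq S$. Suppose also that, of any two blocks of $J$, one is entirely left of the other throughout $J$. Feet are computed over $I$.

**Lemma 17.** For every integer $\nu\ge1$, we can delete $O(\lambda^3\nu)$ members from each block so that the following holds for every $g$ and every $\mathcal W\subseteq\mathcal J$. Call an undeleted member of a block of $J$ a *user* if its foot is in $J$. The number of blocks of intervals in $\mathcal W$ that contain a user is
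$$O\bigl(\lambda|\mathcal W|+\lambda^2|S|/\nu\bigr).$$

*Proof.* Sort $S$ by depth and build a balanced binary tree on this order. We call its nodes *slabs*.

*The deletions.* Let $B$ be a block of $J$, and let $\tau$ be the first portal of $J$. Whenever we are to delete $\nu$ members of a smaller set, we delete all of them.

Delete the $\nu$ shallowest members of $B$, and let $c_B$ be the deepest of these. For each other member $c$, define the following.

- $\sigma(c)$ is the smallest slab containing $c_B$ and $c$.
- $\beta(c)$ is the number of sources of $\sigma(c)$ that, at $\tau$, are right of $c$ but not right of all of $B$.
- For each power of two $K\le|S|$, the time $\kappa_K(c)$ is the last portal $q\le\tau$ of $I$ such that at least $K$ sources of $\sigma(c)$ are left of $c$ at $q$ and right of $c$ at $\tau$. It is $-\infty$ if there is no such portal.

Group these members into $O(\lambda^2)$ *classes* by the values of $\sigma(c)$ and $\lfloor\log_2(1+\beta(c))\rfloor$. From each class delete the $\nu$ rightmost members at $\tau$, and for each $K$ delete $\nu$ members with the largest $\kappa_K$. Each selection is made from the whole class.

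Also make the mirror-image deletions, reversing both the order of the portals and the roles of left and right, while keeping the depth order. Parts 1 and 3 of Lemma 15 are unchanged by this reflection. In all we delete $O(\lambda^3\nu)$ members.

*The blocks of one interval.* Fix $g$ and an interval $J\in\mathcal W$ that has a user, and let $s$ be its deepest user. By symmetry it suffices to count the blocks with users that are left of the block of $s$. Choose one user $u_B$ in each.

Call such a block $B$ *trapped* if $c_B$ is shallower than $u_{B'}$ for some block $B'$ further left. The $\nu$ shallowest members of $B$ then lie between $u_{B'}$ and $s$ throughout $J$, and are shallower than both. By Lemma 15(3), their feet are in $J$. Each source has only one foot, so there are at most $|S|/\nu$ trapped blocks over all intervals.

For the other blocks of $J$, the depth ranges from $c_B$ to $u_B$ are pairwise disjoint. Each range straddles the middle of its slab $\sigma(u_B)$, so these slabs are distinct. At most $\lambda$ of them contain $s$, which accounts for the term $O(\lambda|\mathcal W|)$. Every remaining slab is entirely shallower than $s$.

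*The blocks of one slab.* Fix a slab $\sigma$. List the remaining blocks with $\sigma(u_B)=\sigma$ as $B_1,B_2,\dots$, in the order of their intervals, which are distinct. Let $u_j$ be the user chosen in $B_j$. In its interval, let $\tau_j$ be the first portal, $s_j$ the deepest user, and $q_j$ the foot of $s_j$. Thus $q_{j-1}<\tau_j\le q_j$. Put
$$L_j=\{c\in\sigma: c\text{ is left of }s_j\text{ at }q_j\}.$$
By Lemma 15(3), $L_j$ contains all sources of $\sigma$ with foot less than $q_j$, and none with foot greater than $q_j$. Hence $L_{j-1}\subseteq L_j$ and $u_j\notin L_{j-1}$. By Lemma 15(1), $L_j$ also contains every source of $\sigma$ that is left of $s_j$ at $\tau_j$.

For $c\in L_j$, let $\varphi_j(c)$ count the members of $L_j$ that are deeper than $c$ and right of $c$ at $q_j$. This number is nondecreasing in $j$ and at most $|\sigma|$.

There are at most $2|\sigma|/\nu$ indices $j$ with $|L_j\setminus L_{j-1}|>\nu/2$. Consider any other index $j\ge2$, and write $u=u_j$. For $c$ in the class of $u$, let $\rho(c)$ count the members of $L_j$ that are right of $c$ at $\tau_j$. The difference $\rho(c)-\beta(c)$ is nonnegative and is the same for the whole class. Since $\beta(c)\le2\beta(u)$, and since $u$ was not deleted,
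$$\rho(c)\le2\rho(u)\qquad\text{and}\qquad\rho(u)\ge\nu.$$

At least $\rho(u)/2$ of the sources counted by $\rho(u)$ belong to $L_{j-1}$. All of these were left of $u$ at $q_{j-1}$, because $u\notin L_{j-1}$. So some power of two $K\ge\rho(u)/4$ has $\kappa_K(u)\ge q_{j-1}$.

Since $u$ was not deleted, its class has $\nu$ members $c$ with $\kappa_K(c)\ge q_{j-1}$. They belong to $L_j$, so at least $\nu/2$ of them belong to $L_{j-1}$. Consider one of the latter. At least $K$ sources of $\sigma$ move from its left to its right between $q_{j-1}$ and $\tau_j$. These sources are deeper than $c$ and belong to $L_{j-1}$. Therefore
$$\varphi_j(c)\ge\varphi_{j-1}(c)+K,\qquad\text{while}\qquad\varphi_{j-1}(c)\le\rho(c)\le8K.$$

Thus the potential of $c$ increases by at least one, and by a factor of at least $9/8$. This can happen only $O(\lambda)$ times to each source. As $|\sigma|\ge\nu$ whenever the list is nonempty, the list has $O(\lambda|\sigma|/\nu)$ blocks. The slabs have total size $O(\lambda|S|)$, and the bound follows. ∎

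### 4.5 Putting together

Let $R=\lceil C\lambda\sqrt N\rceil$, where $C$ is a sufficiently large constant.

**Proposition 18.** Suppose that each of $m$ sources has at most $2\lambda R$ disjoint dyadic intervals, called its *windows*, each with at least two portals. We can discard at most $mR/8$ source–window pairs, and assign a vertex $x(s,J)$ to each remaining pair, with the following properties.

1. $d(s,x(s,J))+d(x(s,J),r)\le f_s(r)+\delta$ for all $r\in J$.
2. Fix any $g$ and any family $\mathcal W$ of at most $3\lambda R$ dyadic intervals. The remaining pairs $(s,J)$ such that $J\in\mathcal W$ and $J$ contains the foot of $s$ are assigned $O(\lambda^9R)$ distinct vertices.

*Proof.* Put $M=\lceil C_1m/R\rceil$ and $\nu=\lfloor M/(C_1\lambda^4)\rfloor$, for a large constant $C_1$. If $\nu=0$, then $m=O(\lambda^4R)$ and we take $x(s,J)=s$. So assume $\nu\ge1$.

Discard the $O(\lambda m)$ pairs $(s,J)$ for which $J$ contains a cut gap of $s$. Let $S_I$ be the set of sources for which $I$ is a maximal dyadic interval without a cut gap. By Lemma 14, $S_I$ is tame on $I$, and $\sum_I|S_I|=O(\lambda^2m)$. For $J\subseteq I$, the *fan* $(I,J)$ consists of the sources of $S_I$ that have $J$ as a window. There are at most $2\lambda N$ fans.

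Say that two members of a fan *swap* if their order differs at the two ends of $J$. One then encloses the other on $J$. A source therefore swaps with any other source in at most two of its windows. Discard the pair $(s,J)$ if $s$ swaps with at least $M/2$ members of its fan. This discards at most $4m^2/M\le4mR/C_1$ pairs.

Order the remaining members of each fan at the first portal of $J$. If two of them swap, then every member between them swaps with one of the two. Hence members separated by at least $M-1$ others keep their order throughout $J$.

Cut this order into blocks $B_1,B_2,\dots$ of $M$ members. Discard the first block, the last full block and the incomplete block, for a total of $O(\lambda NM)$ pairs. For each other block $B_i$, let $a_i$ be the first member of $B_{i-1}$ and $b_i$ the last member of $B_{i+1}$. Lemma 16, applied to $a_i$ and $b_i$, gives a vertex with error at most $2\mu_i$, which we assign to all of $B_i$.

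Let $J=[p,q]$, and let $\ell(J)$ be the part of the sum (2) belonging to $J$. The numbers $f_s(q)-f_s(p)$ lie in $[-\ell(J),\ell(J)]$. By Lemma 15(2), they are nonincreasing along $a_i,b_i,a_{i+4},b_{i+4},\dots$. Thus $\sum_i\mu_i\le8\ell(J)$ in each fan, and the sum over all fans is at most $8\lambda^2N\delta$. Discard the blocks with $2\mu_i>\delta$, which hold $O(\lambda^2NM)$ pairs. Property 1 now holds.

Finally apply Lemma 17 to $S_I$ separately for each $I$, each window length, and each parity of the block index. There are at most $2\lambda Rm/M$ blocks, so this discards $O(mR/C_1)$ pairs. The total number of discarded pairs is
$$O\bigl(\lambda m+mR/C_1+C_1\lambda^2Nm/R\bigr).$$
This is at most $mR/8$ if we choose first $C_1$ and then $C$ large enough.

A foot in $J\subseteq I$ is also the foot computed over $I$. Each interval of $\mathcal W$ takes part in $O(\lambda)$ applications of Lemma 17, and the tame sets of all applications have total size $O(\lambda^3m)$. The number of vertices in property 2 is therefore $O(\lambda^2|\mathcal W|+\lambda^5m/\nu)=O(\lambda^9R)$. ∎

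Now let $v'_1,\dots,v'_N$ be a second sequence of portals satisfying the same assumptions, in either direction along the outer face, and put $f'_t(p)=d(t,v'_p)$. The *foot* of an ordered pair $(s,t)$ is the smallest $p$ minimizing $f_s(p)+f'_t(p)$. A vertex $x$ *serves* a pair with foot $p$ if
$$d(s,x)+d(x,v_p)\le f_s(p)+\delta\qquad\text{or}\qquad d(t,x)+d(x,v'_p)\le f'_t(p)+\delta.$$

**Theorem 19.** There are sets $L(v)$ of size $O(\lambda^{12}\sqrt N)$ such that every ordered pair $(s,t)$ is served by a vertex of $L(s)\cap L(t)$.

*Proof.* Let $F$ be the set of pairs not yet served, regarded as a bipartite graph between sources and targets. We serve a quarter of $F$ by adding $O(\lambda^{10}R)$ hubs to each vertex. Then $O(\lambda)$ rounds prove the theorem.

A dyadic interval is *heavy* for a source or target $v$ if it contains the feet of more than $\deg_F(v)/R$ of the pairs of $v$. There are at most $\lambda R$ heavy intervals. The windows of $v$ are its maximal non-heavy dyadic intervals and its heavy single portals. They partition the portals, and there are at most $2\lambda R$ of them. At most $3\lambda R$ dyadic intervals contain a window of $v$.

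The foot of $(s,t)$ lies in one window of $s$ and one window of $t$, and these are nested. By symmetry, assume that the window of $s$ contains the window of $t$ for at least half of $F$. We consider only these pairs. If the window of $s$ is a single portal, both vertices store that portal.

For the other windows, split the sources into $O(\lambda)$ groups with degrees in ranges $[\Delta,2\Delta)$, and apply Proposition 18 to each group. For every pair whose foot lies in a remaining window $J$ of $s$, both $s$ and $t$ store $x(s,J)$. A source stores one hub per window. A target stores $O(\lambda^9R)$ hubs per group, by property 2 with $g=f'_t$.

In a group of $m$ sources, the discarded windows contain the feet of at most $(mR/8)(2\Delta/R)=m\Delta/4$ pairs. Over all groups this is at most $|F|/4$, so at least $|F|/4$ pairs are served. ∎

## 5 Labels

We first apply Theorem 19 to planar graphs at one distance scale, using shortest-path separators and portals as in [12, 18].

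**Lemma 20.** For every connected planar graph and every $D>0$ there are hub sets of size $O(\varepsilon^{-1/2}\log^{13}(n/\varepsilon))$ such that every pair with $d(s,t)\le D$ has a common hub $x$ with $d(s,x)+d(x,t)\le d(s,t)+\varepsilon D/2$.

*Proof.* First let $P$ be a shortest path of length at most $4D$. We construct hubs for the pairs whose canonical path meets $P$. If $P$ has at most two vertices, we use them as hubs.

Otherwise put $\delta=\varepsilon D/8$, and choose $O(1/\varepsilon)$ portals on $P$ so that every vertex of $P$ is within $\delta$ of one. Slit the graph along $P$, and make the new face the outer face. Increase the lengths by at most $\delta/2$ in total, to make shortest paths unique. By repeating portals we can satisfy (2) on both copies of $P$, with $N=O(1/\varepsilon)$. Apply Theorem 19 for each of the four ordered choices of copies of $P$.

Let the path from $s$ to $t$ meet $P$ first at $y$ and last at $y'$. Its initial and final parts survive the slit, and its middle part can be routed along either copy of $P$. Using a portal near $y$, we find that $\min_p(f_s(p)+f'_t(p))\le d(s,t)+3\delta$ for one of the four choices. A vertex that serves this pair has error at most $4\delta=\varepsilon D/2$ in the original graph.

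Now take a shortest-path tree from any root, triangulate the graph, and assign each vertex to an incident triangle. Each vertex stores the original corners of its triangle, and receives a list of edges from Lemma 2. For each listed edge, take the two tree paths from its ends to the root. For each integer $j$, take the part $P$ of each path at distance between $(j-1)D$ and $(j+3)D$ from the root. The vertex stores its hubs for $P$ if its own distance from the root is in $[jD,(j+2)D)$. It thus stores hubs for $O(\log n)$ paths.

Two vertices at distance at most $D$ qualify for a common $j$, and their path stays in the wider range for $j$. If their triangles differ, the path meets the fundamental cycle of an edge on both lists. It therefore meets a path $P$ for which both store hubs. ∎

The number of scales may be large, but each vertex needs only a few of them.

**Proposition 21.** Every planar graph has a hub labeling of stretch $1+\varepsilon$ and size $O(\varepsilon^{-1/2}\log^{15}(n/\varepsilon))$.

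*Proof.* Treat the components separately and contract edges of length zero. For $r\ge0$, the *$r$-clusters* are the components obtained by joining all pairs at distance at most $r$. They have diameter at most $nr$, and form a hierarchy as $r$ grows. A singleton represents itself, and each larger cluster inherits the representative of a largest child. Every vertex stores the representatives of all its clusters. There are $O(\log n)$ of these, since the cluster at least doubles whenever the representative changes.

Let $D$ range over the integer powers of two. A vertex is *light* at $D$ if its $\varepsilon D/(4n)$-cluster has at most half the vertices of its $D$-cluster. By the same doubling argument, a vertex is light at $O(\log n\log(n/\varepsilon))$ scales. At each of them it stores its hubs from Lemma 20. It also stores the representative of the $\varepsilon D/(4n)$-cluster containing more than half of its $D$-cluster, if there is one.

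Suppose that $D/2<d(s,t)\le D$. Then $s$ and $t$ lie in the same $D$-cluster but in different $\varepsilon D/(4n)$-clusters, so at least one of them is light. If both are light, Lemma 20 applies. If only $s$ is light, both store a representative within $\varepsilon D/4$ of $t$. In either case the error is at most $\varepsilon D/2\le\varepsilon\,d(s,t)$. ∎

**Theorem 22.** For fixed $h$, every weighted $K_h$-minor-free graph with $n$ vertices has a hub labeling of stretch $1+\varepsilon$ and size $O(\varepsilon^{-1/2}\log^{20}(n/\varepsilon))$.

*Proof.* Apply Proposition 21 to the planar cover of Theorem 11. Give each vertex the images under $\pi$ of the hubs of all its ports. Any two vertices have ports at exactly their distance, and $\pi$ does not increase distances. ∎

**Corollary 23.** For fixed $h$, every unweighted $K_h$-minor-free graph of diameter $D$ has an exact hub labeling of size $O(\sqrt D\log^{20}n)$.

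*Proof.* Take $\varepsilon=1/(D+1)$. The error is an integer smaller than one. ∎

Appendix B shows that the exponent in Theorem 22 cannot be improved.

## 6 Conclusions

Up to polylogarithmic factors, the worst-case size of $(1+\varepsilon)$-approximate distance labels in $K_h$-minor-free graphs is $\varepsilon^{-1/2}$, for fixed $h\ge5$ and $n=\Omega(\varepsilon^{-2})$. The reduction to planar graphs preserves distances exactly. It therefore transfers any distance labeling of weighted planar graphs to minor-free graphs, at the cost of a polylogarithmic factor and a polynomial increase in the number of vertices.

It remains open whether $O(\varepsilon^{-1/2}\log n)$ words suffice, and whether the load in Theorem 11 can be reduced to $O(\log n)$. Our arguments rely on two shortest paths meeting in a single subpath, so they do not extend directly to directed graphs.

## A Proofs of the topological lemmas

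The first proof uses a tree–cotree decomposition [7]. The idea of following a shortest path through a bounded number of copies of a cut-open surface appears in the work of Kutz [13].

*Proof of Lemma 10.* Triangulate the surface so that each boundary circle is a cycle. An auxiliary boundary vertex receives the bag of a neighboring rim vertex, if there is one, together with itself. As in Proposition 9, take the forest of canonical root paths to the nearest vortex vertices.

Each tree touches the boundary once, so cutting along the forest leaves the surface connected. Choose a spanning tree of the triangles across the interior edges outside the forest. By Euler's formula, $1-\chi=O(1)$ interior edges belong to neither structure, where $\chi$ is the Euler characteristic. Let $K$ consist of these edges and the root paths of their ends.

Cutting along $K$ produces a disk $\Omega$. Indeed, gluing the triangles along the dual tree gives a disk, and the forest edges outside $K$ can then be closed up leaf by leaf. If $K$ is empty, the graph is already rimmed.

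Otherwise divide $K$ into $O(1)$ *branches* at its branching vertices, its boundary vertices and the ends of its non-forest edges. Each branch gives two partner *sides* of $\Omega$. Take a star for every vertex in the bags at the boundary vertices of $K$, and delete those bags. The vortices now fall into disjoint segments, attached to $\Omega$ between its sides.

Start with one copy of $\Omega$, including these segments. For a sufficiently large constant number of rounds, glue a fresh copy to every free side along its partner side. The union is a disk with $O(1)$ copies of each vertex, all of which we make ports. Give singleton bags to the boundary vertices outside the vortex segments, and push the boundary edges inward. The result is a rimmed graph that covers the original graph.

Let $\gamma$ be a canonical path avoiding the deleted bags. It meets each root path in a subpath. So it splits into $O(1)$ pieces, each of which lies in one branch or has no edge and no interior vertex in $K$. Each piece lifts to $\Omega$.

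Any two copies in $\Omega$ of an undeleted vertex of $K$ are related by $O(1)$ identifications of sides, as we see by walking around that vertex on the surface. We can therefore lift the pieces one after another, starting in the first copy and moving to an adjacent copy $O(1)$ times. The lift has the same length as $\gamma$, so it realizes the ends of $\gamma$. ∎

*Proof of Lemma 12.* Thicken the vertices to disks and the edges to strips. Draw each path through its disks and strips in order, with crossings only in disks, and minimize the total number of crossings, including self-crossings. A self-crossing can be removed by deleting a loop.

Suppose that two curves have two common points. Between these points both follow the same path of the graph, by uniqueness of shortest paths. Exchanging the two portions, and separating the curves where they now touch, reduces the number of crossings. This contradicts minimality. ∎

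*Proof of Lemma 13.* Separate the ends of the two arches slightly along the line. The only possible crossings are between $a\to q$ and $c\to p$, and between $a\to p$ and $c\to q$. They cannot both occur, because a four-cycle has no drawing in which every two edges meet exactly once [19].

If the order changes between $p$ and $q$, the four ends do not alternate. The number of crossings is then even, hence zero, and the arch of $c$ lies under that of $a$. This is case 1.

Otherwise the ends alternate, and there is exactly one crossing $z$. It divides the arches into four arms. The two *outer arms* go from $z$ to $p$ along the arch of $a$, and from $z$ to $q$ along the arch of $c$. Each of the two *inner arms* lies under the other arch. If $z$ is on $a\to q$ and $c\to p$, then both sources lie on outer arms, which is case 2. Otherwise both lie on inner arms, which is case 3. ∎

*Proof of Lemma 14.* Take the shortest-path tree of $H$ rooted at $v_1$. Extend $H$ to a triangulation, assign each vertex to an incident triangle, and place its source tip in that triangle, close to the vertex. The new edges are used only to define the dual tree, and the pendant edges of the portals may cross them. Attach to $v_1$ an additional portal $0$, to the left of all others.

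For each non-tree edge $e$ of the triangulation, attach two pendant *markers* to its ends, just beside $e$ and in the same triangle. Join the markers by a *link* running alongside $e$, disjoint from $H$ and from the pendant edges of the sources. Include the paths from the markers to portal $0$ when applying Lemma 12. The link and the two marker curves form a closed curve. Modulo two, it separates the sources just as the fundamental cycle of $e$ separates their triangles.

Apply Lemma 2 to the dual tree. The *references* of a source are the markers of the edges on its list and the other sources of its triangle. Its cut gaps are the gaps on which it encloses a reference. There are $O(\lambda)$ of them.

Suppose that $a$ and $c$ enclose each other on $[p,q]$, with $a$ on the left. If they share a triangle, then $c$ is a reference of $a$ and we are done. Otherwise some edge on both lists separates their triangles.

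Use the notation of the preceding proof. Let $U$ be the union of the regions under the two arches, which is bounded by the outer arms and the line. Let $\eta$ be the curve from $a$ through $z$ to $c$ along the inner arms. The closed curve of the separating edge crosses $\eta$. Its link avoids $\eta$, so a marker curve crosses $\eta$, at a point of $U$.

Say that this crossing is between $a$ and $z$; the other case is symmetric. That part of $\eta$ and the outer arm from $z$ to $p$ both belong to $a\to p$. So the marker curve does not cross this outer arm, and it crosses the other outer arm at most once. It visits $U$ and ends at portal $0$, outside $U$. Hence the marker lies in $U$. It is enclosed by $a$ or by $c$ on a gap of $[p,q]$, and this is a cut gap. ∎

## B Long labels are necessary

We encode an arbitrary set of pairs in the approximate distances between a few vertices, and count labels as in [10].

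**Theorem 24.** For sufficiently small $\varepsilon$, every $(1+\varepsilon)$-approximate distance labeling scheme for weighted planar graphs uses a label of $\Omega(\varepsilon^{-1/2})$ bits on some graph with $O(\varepsilon^{-2})$ vertices.

*Proof.* Let $k=\lfloor1/(3\sqrt\varepsilon)\rfloor$, and put $a_i=(0,i)$ and $b_i=(k,i)$ for $0\le i\le k$. For a set $F\subseteq\{1,\dots,k\}^2$, draw the segments $a_ib_j$ with $(i,j)\in F$, together with $a_0b_0$, $a_0a_k$ and $b_0b_k$. Place a vertex at every $a_i$, every $b_i$ and every crossing, and use Euclidean lengths. This gives a connected planar graph with $O(k^4)$ vertices.

Fix $i,j\ge1$ and let $\ell=|a_ib_j|\le\sqrt2\,k$. If $(i,j)\in F$, the distance from $a_i$ to $b_j$ is $\ell$. Otherwise consider any path between them.

- If it uses an edge parallel to $a_ib_j$, then it reaches distance at least $1/\sqrt2$ from the line $a_ib_j$. Its length is at least $\sqrt{\ell^2+2}$.
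- If it does not, then each of its edges makes an angle of at least $1/(2k)$ with that line, because all finite slopes are multiples of $1/k$ in $[-1,1]$. Its length is at least $\ell/\cos(1/(2k))$.

Both bounds are at least $(1+1/(8k^2))\ell>(1+\varepsilon)\ell$. Therefore the labels of $a_1,\dots,a_k,b_1,\dots,b_k$ determine $F$. There are $2^{k^2}$ choices of $F$, so for one of them some label has $\Omega(k)$ bits. ∎
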